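\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\sign}{sign}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\tf}{\textsc{f}}
\newcommand{\rc}{\mathtt c}
\newcommand{\rf}{\mathtt f}

\begin{document}

\title[Infinite order transition for self-avoiding copolymers]
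{The localization transition of self-avoiding copolymers is of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We weight the self-avoiding walk $S$ on $\Z^d$, $d\ge3$, by
$\exp(\gl\sum_{n=1}^N(\go_n+h)\sign(S_n))$, where $\sign$ records the side of a fixed hyperplane and the charges $\go_n$ are IID and quenched. This is the random copolymer at a selective interface with full excluded volume. It is localized at the interface for $h<h_c(\gl)$ and delocalized otherwise.

We prove that for every $\gl>0$ the transition is of infinite order: the excess free energy at $h_c(\gl)-\delta$ vanishes faster than any power of $\delta$. This includes the physical dimension $d=3$ and uses no unproved hypothesis on the self-avoiding walk. We also obtain path estimates in the whole delocalized region, critical curve included. For example, along an infinite set of lengths $N$ (conjecturally all), a ring puts $O(\log N)$ monomers in the unfavorable solvent if $h>h_c(\gl)$, and $N^{o(1)}$ if $h=h_c(\gl)$.

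The proof grafts loops carrying exceptionally favorable charges onto the chain. The grafts can be recognized from their charges, so the freedom in placing them is a gain of entropy. A delocalized chain with many contacts would gain too much.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The self-avoiding model and its free energy}
Fix $d\ge3$. We write $e_1,\dots,e_d$ for the unit vectors of $\Z^d$ and $|x|$ for the $\ell^1$ norm, in which all distances are measured. The {\sl height} of $x$ is $x_d$, and {\sl horizontal} means orthogonal to $e_d$. Fix $\Delta_*\in[0,1]$ and set
\[
\Delta(x)=\begin{cases}0& x_d\ge0,\\ \Delta_*& x_d=-1,\\ 1& x_d\le-2,\end{cases}
\qquad\qquad \sign(x)=1-2\Delta(x).
\]
For $\Delta_*=1$ the interface lies between two lattice layers. For $\Delta_*=1/2$ it is a neutral layer.

Let $\Omega_N^\rf$ be the set of $N$--step nearest neighbor self-avoiding walks with $S_0=0$. For even $N\ge4$, let $\Omega_N^\rc$ be the set of {\sl rings}: nearest neighbor paths with $S_0=S_N=0$ and $S_1,\dots,S_N$ distinct. For $\gl>0$, $h\in\R$ and $a\in\{\rf,\rc\}$, the copolymer measure on $\Omega^a_N$ is
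\begin{equation}\label{eq:model}
\bP^a_{N,\go}(S)\,\propto\,\exp\Big(\gl\sum_{n=1}^N(\go_n+h)\sign(S_n)\Big).
\end{equation}

\begin{definition}[Assumptions on the charges]\label{def:omega}
Under $\bbP$ the variables $\go_n$ are IID and centered, with unit variance, and
$\Lambda(t):=\log\bbE\, e^{-t\go_1}$ is finite for all $t\in\R$.
\end{definition}

These assumptions hold throughout. Let $\mu=\lim_N|\Omega_N^\rf|^{1/N}$ be the connective constant. Put $\xi_n=-2\gl(\go_n+h)$, and call these variables charges too. The {\sl weight} of a sequence of sites is
\begin{equation}\label{eq:weight}
W(S_1,\dots,S_N)=\mu^{-N}\exp\Big(\sum_{n=1}^N\xi_n\Delta(S_n)\Big).
\end{equation}
Then $\bP^a_{N,\go}(S)=W(S)/Z^a_{N,\go}$, where $Z^a_{N,\go}=\sum_{S\in\Omega_N^a}W(S)$. The excess free energy is
\begin{equation}
\tf(\gl,h)=\limsup_{N\to\infty}\frac1N\log Z^\rf_{N,\go}.
\end{equation}
It is almost surely constant, by the zero--one law. We shall not need the existence of the limit, for which see \cite{MCW} in the case of two-valued charges. The function $\tf(\gl,\cdot)$ is non-increasing and Lipschitz. It is non-negative, since walks confined to $\{x_d\ge0\}$ still have growth rate $\mu$. We set
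\[
h_c(\gl)=\inf\{h\ge0:\ \tf(\gl,h)=0\}.
\]
The chain is called {\sl localized} if $0\le h<h_c(\gl)$ and {\sl delocalized} if $h\ge h_c(\gl)$.

The problem goes back to Garel, Huse, Leibler and Orland \cite{GHLO}. Most of the mathematical work, such as \cite{BdH,BG,GT}, replaces $S$ by a directed walk, whose excursions from the interface are independent. The self-avoiding model has no such structure. Maritan, Riva and Trovato \cite{MRT} bounded its free energy under a hypothesis on the number of certain walks. Martin, Causo and Whittington \cite{MCW} proved that it has a transition. Madras and Whittington \cite{MW} refined the phase diagram and gave an unconditional version of the result of \cite{MRT}.

Our first step yields the following bounds. The upper one is the annealed bound. The lower one is the counterpart of the bound of Bodineau and Giacomin \cite{BG} for the directed walk, in which $\theta_d$ is replaced by $2/3$. Set
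$h^{(s)}(\gl)=\Lambda(2\gl s)/(2\gl s)$.

\begin{theorem}\label{th:curve}
There is $\theta_d\in(0,1]$, depending only on $d$, such that for all $\gl>0$
\[
h^{(\theta_d)}(\gl)\,\le\, h_c(\gl)\,\le\, h^{(1)}(\gl).
\]
In particular $h_c(\gl)$ is of order $\gl$ as $\gl\searrow0$.
\end{theorem}

The question we address is the order of the transition. For directed models, the smoothing inequality of Giacomin and Toninelli \cite{GTsmooth} shows that the order is at least two. Renormalization arguments for directed copolymer and pinning models predict that it is infinite \cite{Monthus,TC,DR}. This was confirmed for a hierarchical toy model in \cite{CDDHLS}, and for the renewal copolymer with tail exponent $\alpha=0$ in \cite{BGL}. In both cases the critical point is explicit. For the self-avoiding copolymer the order has been studied numerically \cite{CW,HIMSW}, but we know of no rigorous result, not even one excluding a first order transition. Our main theorem determines the order.

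\begin{theorem}\label{th:main}
For every $d\ge3$, every $\gl>0$ and every $k>0$,
\[
\lim_{\delta\searrow0}\ \delta^{-k}\,\tf\big(\gl,h_c(\gl)-\delta\big)\,=\,0 .
\]
\end{theorem}

\subsection{From the order of the transition to the paths}
Let $\cN=\sum_{n=1}^N\Delta(S_n)$ count the monomers in the unfavorable solvent. For the directed model, Giacomin and Toninelli \cite{GT} proved that $\cN=O(\log N)$ when $h>h_c(\gl)$. Their argument uses a small change of $h$ within the delocalized region, so it does not reach the critical curve. The next result does reach it, for self-avoiding chains.

Let $p_N$ be the number of $N$--step self-avoiding polygons, unrooted and unoriented, up to translation. From now on $\gamma=\theta_d/2$, and $C$ denotes constants that depend only on $d$.

\begin{theorem}\label{th:path}
Fix $\gl>0$ and $\eta>0$. For all large $N$ (even if $a=\rc$), all $h\ge h_c(\gl)$ and all $m\ge0$,
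\[
\bbE\,\bP^a_{N,\go}(\cN\ge m)\,\le\, D_N^a\,
\exp\Big(-2\gamma\gl\,\big(h-h_c(\gl)+N^{-\eta}\big)\,m\Big),
\]
where $D_N^\rc=N^C(\mu^N/p_N)^\gamma$ and $D_N^\rf=e^{C\sqrt N}$.
\end{theorem}

The bound $p_N\ge N^{-C}\mu^N$ holds for infinitely many $N$, see \eqref{eq:window}, and is expected for all even $N\ge 4$. Along these lengths a ring has $\cN=O(\log N)$ for $h>h_c(\gl)$ and $\cN\le N^{o(1)}$ for $h=h_c(\gl)$. For all lengths and both boundary conditions we get $\cN\le N^{1/2+o(1)}$ at criticality.

Theorems \ref{th:main} and \ref{th:path} come from one finite volume estimate. A {\sl polygon} will mean a sequence $Q=(S_1,\dots,S_n)$ of $n\ge4$ distinct sites in which cyclically consecutive sites are adjacent. Its {\sl root} is $S_n$. Let $\cP_n$ be the set of polygons of length $n$ with root in $\{je_d:|j|\le n\}$, and set
\[
Z_n(\Gamma)=\sum_{Q\in\Gamma}W(Q)\quad\text{for }\Gamma\subset\cP_n,
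\qquad Z_n=Z_n(\cP_n).
\]

\begin{theorem}\label{th:key}
Fix $\gl>0$ and $\eta>0$. For all large even $n$,
\[
\bbE\big[Z_n^{\gamma}\big]\le n^C\qquad\text{at }h=h_c(\gl)-n^{-\eta}.
\]
\end{theorem}

The proof has three steps.
\begin{enumerate}
\item At $h_c(\gl)$ there is a largest $\theta$ for which the moments $\bbE [Z_n^\theta]$ do not grow exponentially, and $0<\theta\le1$. Since $\theta$ is maximal, a stretch of $O(\log n)$ charges can give a loop the weight $n^{2/\theta}$ with probability nearly $n^{-2}$.
\item Grafting such a loop at a given place changes the moment of order $\theta$ by a factor $n^{-\gep}$ at worst. The stretch is so rare that it marks the place of the graft, so different places contribute additively. Hence a polygon cannot have room for a graft at many places.
\item A polygon might have many contacts and still leave little room, by covering the interface densely. We cut such a polygon into smaller ones that do leave room.
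\end{enumerate}

Step (1) adapts the rare stretch strategy of \cite{BG,GTsmooth}. Fractional moments were brought to copolymers in \cite{T,BGLT}. A critical moment exponent is also central in Lacoin's proof that the transition of the directed polymer in a bulk random environment is smooth \cite{Lacoin}, although the mechanism there is different. Gaining entropy by joining polygons is an idea of Madras \cite{Madras}. Step (2) is close in spirit to the polygon insertion of \cite{DGHM}, where the place of insertion is recognized from an intersection.

Theorem \ref{th:curve} is proved in Section \ref{sec:curve} and Theorem \ref{th:key} in Section \ref{sec:key}. Theorems \ref{th:main} and \ref{th:path} are deduced in Section \ref{sec:order}. Section \ref{sec:further} treats random adsorption and lists what remains open.

\section{Proof of Theorem \ref{th:curve}}\label{sec:curve}

We write $c$ for positive constants that may depend on all the fixed data, but not on the lengths $k$, $n$, $L$. We often use that $(\sum_i t_i)^s\le\sum_i t_i^s$ for $t_i\ge0$ and $0<s\le1$. We also use that weights are unchanged by maps which preserve heights.

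\subsection{Classical facts on self-avoiding walks}
We need three published results.

\smallskip\noindent{\sl Counting} (\cite{HW}, \cite[\S\S3.1--3.2]{MS}). For even $n\ge4$,
\begin{equation}\label{eq:HW}
e^{-C\sqrt n}\mu^n\le p_n\le (d-1)\mu^n .
\end{equation}

\noindent{\sl Unfolding} (\cite{HW,HTW}). For each coordinate $i$ there is an at most $e^{C\sqrt n}$--to--one map from $\Omega_n^\rf$ to itself with the following properties. It changes only the $i$--th coordinates of the vertices. In the image, this coordinate attains its minimum at the first vertex and its maximum at the last one.

\smallskip\noindent{\sl Kesten's estimates} (\cite{Kesten}, \cite[\S\S3.1, 3.2, 7.5]{MS}). The number $\beta_n$ of $n$--step bridges satisfies $\sum_n\beta_n\mu^{-n}=\infty$. For large $n$ one has $p_{2n+2}\ge n^{-C}\beta_n^2$, and for large even $n$ one has $p_{n+2}/p_n\ge\mu^2-Cn^{-1/3}$.

\smallskip
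The first two of Kesten's estimates give $p_L\ge L^{-C}\mu^L$ for infinitely many even $L$. With the third we find that, for infinitely many $L$,
\begin{equation}\label{eq:window}
p_n\ge L^{-C}\mu^n\qquad\text{for all even }n\in[L,L+L^{1/3}].
\end{equation}

\subsection{The block lemma}\label{sec:block}
Every polygon has an edge in the hyperplane on which its first coordinate is minimal, and a different edge in the hyperplane on which it is maximal. For each $Q\in\cP_n$ fix two such edges, and call them {\sl left} and {\sl right}. The {\sl type} of $Q$ records the indices and the positions of their endpoints. We identify a type $\tau$ with the corresponding subset of $\cP_n$. There are at most $n^C$ types. For fixed $(\gl,h)$ define
\begin{equation}
\Theta=\big\{s>0:\ \bbE[Z_n(\tau)^s]\le1\ \text{ for all $n$ and all types }\tau\subset\cP_n\big\}.
\end{equation}
By Jensen's inequality and continuity in $s$, if $\Theta$ is non-empty and bounded then $\Theta=(0,\theta]$ for some $\theta$. Summing over types gives
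\begin{equation}\label{eq:apriori}
\bbE[Z_n^s]\le n^C\qquad\text{for }s\in\Theta\cap(0,1].
\end{equation}

Suppose now that $s>0$ is not in $\Theta$. Fix $n_0$ and a type $\tau\subset\cP_{n_0}$ with $\bbE[Z_{n_0}(\tau)^s]>1$. Set
\begin{equation}\label{eq:constants}
r=2n_0,\qquad B=\{-r,\dots,r\}^d,\qquad K=dr+1,\qquad t_0=(2K+1)^d.
\end{equation}

Take $Q_1,\dots,Q_k\in\tau$. Reflect those of even index in the first coordinate. Then translate the $k$ polygons along $e_1$ so that they occupy consecutive disjoint slabs, the first of which starts at $x_1=r+1$. Since they have the same type, the facing extreme edges of two consecutive polygons are opposite sides of a unit square. Replace each such pair by the other two sides of the square, and erase the left edge of $Q_1$.

The result is a self-avoiding walk with $kn_0$ vertices. We orient it by a fixed choice of its first endpoint and call it a {\sl block}. It lies in $\{r+1\le x_1\le r+kn_0\}$, within distance $r$ of the first axis. Its endpoints are $z+e_1$ and $z'+e_1$, where $z,z'\in B$ depend only on $\tau$. The order in which the block visits the vertices of the $Q_i$ depends only on $\tau$ and $k$. So the total weight $Y_k$ of all blocks is a product of $k$ independent copies of $Z_{n_0}(\tau)$.

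A {\sl graft of kind} $(t_1,t_2,\pm)$, with $0\le t_1,t_2\le t_0$, is a walk with
\[
b=t_1+kn_0+t_2
\]
vertices. It consists of $t_1$ {\sl connecting} vertices, a block run forwards ($+$) or backwards ($-$), and $t_2$ more connecting vertices. The block may be moved by a lattice isometry that preserves heights.

Fix $A$ with $\bbP(|\xi_1|\le A)\ge1/2$. Given a kind and $\alpha>0$, call a string of $b$ charges {\sl good} if its first $t_1$ and last $t_2$ entries lie in $[-A,A]$, and the remaining ones, read in the direction $\pm$, give $Y_k\ge e^{\alpha k}$. Let $q$ be the probability that a string is good.

\begin{lemma}\label{lem:block}
One can choose $\alpha>0$ so that the following hold for all large $k$ and all kinds.
\begin{enumerate}
\item $q\ge c\,e^{-s\alpha k}$, and $q\le e^{-\theta\alpha k}$ for every $\theta\in\Theta$.
\item Given a good string, the connecting vertices and the isometry, the weight of the graft summed over all blocks is at least $c\,e^{\alpha k}$.
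\end{enumerate}
\end{lemma}

\begin{proof}
The convex function $\psi(t)=\log\bbE[Z_{n_0}(\tau)^t]$ is finite on $\R$, and $\psi(0)=0<\psi(s)$. Choose $\alpha$ with
\[
0\le s\psi'(s)-\psi(s)<s\alpha<s\psi'(s).
\]
Cram\'er's theorem gives $\bbP(Y_k\ge e^{\alpha k})\ge e^{-s\alpha k}$ for large $k$. The connecting charges cost at most a factor $2^{-2t_0}$. The upper bound on $q$ is Markov's inequality. For (2), each connecting vertex contributes a factor at least $\mu^{-1}e^{-A}$.
\end{proof}

To attach blocks we use that the graph $B$ is $2$--connected. By Menger's theorem, any two distinct sites of $B$ can be joined to $\{z,z'\}$ by two disjoint paths in $B$.

\subsection{Rare stretches}
A directed walk can wait for a favorable stretch in the upper solvent, for any prescribed time, at a polynomial cost. Here \eqref{eq:window} provides only some waiting times, but enough of them.

\begin{proposition}\label{prop:rare}
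There is $\theta_d\in(0,1]$, depending only on $d$, such that $\tf(\gl,h)=0$ implies $\theta_d\in\Theta$.
\end{proposition}

\begin{proof}
Let $s\notin\Theta$ and use the blocks of Lemma \ref{lem:block}. We show that $\tf(\gl,h)>0$ if $s$ is below a constant depending on $d$. Take a large $L$ satisfying \eqref{eq:window}, and put $k=\lfloor(\log L)/(8s\alpha)\rfloor$. Then
\begin{equation}\label{eq:rarepar}
b=O(\log L),\qquad q\ge cL^{-1/8},\qquad e^{\alpha k}\ge cL^{1/(8s)}.
\end{equation}

\smallskip\noindent{\sl Links.}
A {\sl link} of width $w$ is a pair of disjoint self-avoiding walks: a {\sl forward strand} from $0$ to $we_1$, and a {\sl backward strand} from $we_1+e_2$ to $e_2$. Apart from their endpoints, both lie in $\{0<x_1<w\}$. Let $f$ and $f'$ be their numbers of steps.

Fix an even $n\in[L,L+L^{1/3}]$. By symmetry, at least $p_n/d^2$ of the polygons counted by $p_n$ meet at least $n^{1/d}$ hyperplanes orthogonal to $e_1$ and have an edge parallel to $e_2$ in the leftmost one. Translate this edge to $\{e_1,e_1+e_2\}$. Erase it, and erase an edge in the rightmost hyperplane. Two arcs remain. Sort the polygons by the endpoints and the lengths of the two arcs. The largest class has at least $L^{-C}\mu^n$ elements.

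Take two members of this class. Join the arcs of the first to the mirror images of the arcs of the second by two edges parallel to $e_1$. Add one such edge at each of the four free ends. This gives a family of links with common values of $w\ge L^{1/d}$, $f$ and $f'$, and with $f+f'=2n+2$.

Every link has a horizontal edge at its minimal height. Pass to a subfamily in which one such {\sl lowest edge} is the same step of the same strand, with the same initial and final sites. The family still has at least
\begin{equation}\label{eq:family}
L^{-C}\mu^{f+f'}
\end{equation}
elements.

Different $n$ give different pairs $(f,f')$. So one of $f$, $f'$ takes at least $L^{1/6}/2$ values. The reflection $x_2\mapsto1-x_2$ exchanges the roles of the strands and preserves heights, so we may assume that $f$ does. Let $-D$ be the minimal height over all the families. Choose a family attaining it, and take a copy, reflected if necessary so that its lowest edge is on the forward strand. Call its members {\sl anchors}.

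Raise all links by $D+r+1$. They now lie at height at least $r+1$, and the lowest edge of the anchors is at height $r+1$. Translate $B$ and the blocks horizontally so that the center of $B$ is below an endpoint of this edge. The two sites just below the edge then belong to the translate of $B$. By Menger's theorem we can insert a graft between the endpoints of the edge. This graft lies at height at most $r$. Its kind and its connecting vertices are the same for all anchors and all blocks.

\smallskip\noindent{\sl The strategy.}
Select $T=\lceil L^{1/7}\rceil$ families whose forward lengths $f_1<\dots<f_T$ have gaps at least $b$. Start at the origin with $D+r+1$ upward steps, and proceed in rounds. In each round we append the forward strand of a link from one of the $T$ families, and then that of an anchor.

The $T$ choices would put the graft of this anchor on $T$ disjoint strings of charges. Inspect these strings in increasing order. At the first good one, stop, use that family and insert the graft. Call such a round a success. If none is good, use the last family and insert no graft.

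Since $f_1\ge L^{1/d}>b$, each round inspects only charges located after all those inspected before. So the outcomes of the rounds are IID. By \eqref{eq:rarepar}, a success has probability $1-(1-q)^T\ge1/2$.

After $J$ rounds take one step $e_2$ and return along the backward strands. The resulting walk is self-avoiding. Indeed, the links occupy consecutive slabs, and the grafts lie below all links. Each graft has diameter $O(\log L)$. It is separated from the other grafts, and from the initial vertical segment, by a link of width at least $L^{1/d}$.

Given the charges, all these walks have the same length $N_J$, with $J\le N_J\le CLJ$. Distinct choices of links and blocks give distinct walks. Outside the grafts $\Delta=0$. If there are $J'$ successes, then \eqref{eq:rarepar}, \eqref{eq:family} and Lemma \ref{lem:block}(2) give
\[
\log Z^\rf_{N_J,\go}\ \ge\ -CL-C_0J\log L+J'\log\big(cL^{1/(8s)}\big),
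\]
where $C_0\ge1$ depends only on $d$. Almost surely $\lim_J J'/J\ge1/2$. Hence $\tf(\gl,h)>0$ if $s\le\theta_d:=1/(32C_0)$ and $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:curve}]
The condition $\bbE\, e^{s\xi_1}\le1$ is equivalent to $h\ge h^{(s)}(\gl)$. If it holds for $s=1$, then $\bbE\, e^{\xi_1\Delta(x)}\le1$ for all $x$, so $\bbE Z^\rf_{N,\go}\le|\Omega^\rf_N|\mu^{-N}$. Markov's inequality and the Borel--Cantelli lemma then give $\tf(\gl,h)=0$. This proves the upper bound.

Next, root each of the $p_n$ polygons at a highest vertex and put this vertex at $-2e_d$. Some type $\tau$ contains $n^{-C}p_n$ of them, so
\[
Z_n(\tau)\ge n^{-C}p_n\mu^{-n}\exp(\xi_1+\dots+\xi_n).
\]
Taking moments and letting $n\to\infty$, we see from \eqref{eq:HW} that
\begin{equation}\label{eq:allbelow}
s\in\Theta\quad\Longrightarrow\quad \bbE\, e^{s\xi_1}\le1 .
\end{equation}
By continuity $\tf(\gl,h_c(\gl))=0$. So $\theta_d\in\Theta$ at $h=h_c(\gl)$, and \eqref{eq:allbelow} is the lower bound.
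\end{proof}

The function $s\mapsto h^{(s)}(\gl)$ is strictly increasing and $h_c(\gl)\le h^{(1)}(\gl)$. So we have also proved that
\begin{equation}\label{eq:theta}
\text{at }h=h_c(\gl),\qquad \Theta=(0,\theta]\quad\text{with}\quad\theta_d\le\theta\le1 .
\end{equation}

\section{Proof of Theorem \ref{th:key}}\label{sec:key}

In this section $h=h_c(\gl)$ and $\theta$ is given by \eqref{eq:theta}. Fix $\eta\in(0,1)$ and put $\gep=\eta/5$. Apply Section \ref{sec:block} with $s=(1+\gep)\theta\notin\Theta$. This fixes $\tau$, $\alpha$ and the constants \eqref{eq:constants}. For a large integer $L$, now arbitrary, set
\[
k=\Big\lceil\frac{2\log L}{\theta\alpha}\Big\rceil,\qquad \ell=kn_0+2t_0=O(\log L).
\]
Every graft has $b\le\ell$. By Lemma \ref{lem:block},
\begin{equation}\label{eq:q}
q\le L^{-2},\qquad q\,e^{\theta\alpha k}\ge cL^{-2\gep}.
\end{equation}

The {\sl footprint} of a polygon $Q$ is
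\[
\cF(Q)=\{y\in\Z^d:\ y_d=0,\ \mathrm{dist}(y,Q)\le K\}.
\]
A point $y\in\cF(Q)$ is {\sl exposed} if, for $i=1$ or for $i=2$, none of $y+e_i,\dots,y+\ell e_i$ is in $\cF(Q)$. Let $X(Q)$ be the number of exposed points.

\subsection{The surgery lemma}

\begin{lemma}\label{lem:surgery}
Let $y$ be exposed for $Q=(S_1,\dots,S_n)$, with indices read modulo $n$. There is an index $i$ such that one obtains a polygon by possibly moving $S_i$ and then inserting a graft between $S_i$ and $S_{i+1}$. The block of the graft is arbitrary, and no other part of the operation depends on it. The sites $S_i$, $S_{i+1}$ and all new sites are within distance $\ell$ of $y$.
\end{lemma}

\begin{proof}
We may assume that $y=0$ and that the free direction is $e_1$. Then $Q$ avoids the balls $\{|x-te_1|\le K\}$ for $1\le t\le\ell$. These balls contain $\{|x|<K\}$, which contains $B$. They also contain every block. The set $\cA$ of vertices of $Q$ with norm $K$ is not empty, and every $v\in\cA$ has $v_1\le0$.

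Let $\cU$ be the set of neighbors along $Q$ of the points of $\cA$. They all have norm $K+1$. A {\sl parent} of $u\in\cU$ is a lattice neighbor of $u$ with norm $K$. We claim that there are $v\in\cA$, a neighbor $u$ of $v$ along $Q$, and a parent $v'\ne v$ of $u$, such that
\begin{equation}\label{eq:cases}
v'\notin Q,\qquad\text{or}\qquad v'\text{ is the other neighbor of $u$ along $Q$}.
\end{equation}

Suppose not. Then each $u\in\cU$ has exactly one neighbor along $Q$ in $\cA$, so $|\cU|=2|\cA|$. Moreover all parents of points of $\cU$ are in $\cA$. Let each $u\in\cU$ send the mass $|u_j|/(K+1)$ to the parent obtained by decreasing $|u_j|$, for each $j$ with $u_j\ne0$. Each $u$ sends total mass $1$. Each $v\in\cA$ receives at most
\[
\sum_{j=1}^d\frac{|v_j|+2}{K+1}=\frac{K+2d}{K+1}<2 .
\]
So $|\cU|<2|\cA|$, a contradiction. This proves the claim.

Write $v=o+e$, $v'=o+e'$ and $u=o+e+e'$. Here $e,e'$ are orthogonal signed unit vectors, $|o|=K-1$, and $o,e,e'$ lie in a common closed orthant. Let $o=o_0,o_1,\dots,o_{K-1}=0$ be a shortest path. The sites $o_t+e$ and $o_t+e'$ are distinct and have norm $K-t$. So they form two disjoint paths starting from $v$ and $v'$, which avoid $Q$ for $t\ge1$. These paths also avoid the blocks, because their first coordinates lie between $0$ and $u_1\le1$.

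Stop each path at its first visit to $B$. Continue them by two disjoint paths in $B$ to $\{z,z'\}$, and join their ends by any block. This gives a self-avoiding walk $\pi$ from $v$ to $v'$ whose inner vertices avoid $Q$. Outside the block it stays in $\{|x|\le K\}$, which has at most $t_0$ sites.

In the first case of \eqref{eq:cases}, replace the edge $vu$ by $\pi$ followed by the edge $v'u$. No vertex is moved. In the second case, replace the path $v,u,v'$ by $\pi$. Then $u=S_i$, and the first inner vertex of $\pi$, in the orientation of $Q$, is the new position of $S_i$. In both cases the other new vertices form a graft.
\end{proof}

\subsection{The cost of exposed points}

\begin{proposition}\label{prop:exposed}
For all large $L$, all $n\le L$ and all $t\ge0$,
\[
\bbE\big[Z_n(X\ge t)^{\theta/2}\big]\le L^C\exp\big(-tL^{-\eta}\big).
\]
\end{proposition}

\begin{proof}
{\sl Choice of the places.}
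If $X(Q)\ge t$, we can select $t/(4\ell+1)^d$ exposed points at mutual distances larger than $2\ell$. Discard the one, if any, that is within distance $\ell$ of the root. The operations of Lemma \ref{lem:surgery} at the other points take place in disjoint balls. So any subset of them can be performed together, and the root is not affected.

The number of kinds does not depend on $L$. Hence $M=\lfloor ct/\ell^d\rfloor$ of these operations use grafts of one kind. Fix such a choice for each $Q$, and let $I(Q)\subset\{1,\dots,n-1\}$ be the set of their $M$ indices. It suffices to bound $\bbE[Z_n(\Gamma)^{\theta/2}]$, where $\Gamma\ne\emptyset$ is the set of polygons for which a given kind was chosen. The length $b$ and the good strings now refer to this kind.

Put
\[
j=\lfloor ML^{-4\gep}/e\rfloor,\qquad n'=n+jb\le L^2 .
\]
Then $j/2\ge tL^{-\eta}-1$ for large $L$. If $j=0$ the claim follows from \eqref{eq:apriori}, so assume $j\ge1$. For $I\subset\{1,\dots,n\}$ with $|I|=j$, let $\Gamma_I=\{Q\in\Gamma:I\subset I(Q)\}$. The ratios $Z_n(\Gamma_I)/Z_n(\Gamma)$ lie in $[0,1]$ and sum to $\binom Mj$. Since $\theta\le1$,
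\begin{equation}\label{eq:entropy}
\sum_I Z_n(\Gamma_I)^\theta\ \ge\ \binom Mj Z_n(\Gamma)^\theta .
\end{equation}

\smallskip\noindent{\sl A penalty for atypical charges.}
For a finite sequence $\xi$, let $g(\xi)$ be the number of good strings of $b$ consecutive entries. For $\xi\in\R^n$ put
\[
V(\xi)=\frac{g(\xi)}b+\sum_{i=1}^n\big(|\xi_i|-\gep\log L\big)_+ .
\]
Strings whose starting points are congruent modulo $b$ are disjoint. H\"older's inequality over the $b$ residue classes gives $\bbE\, e^{2g/b}\le(1+e^2q)^L$. Also
\[
\bbE\, e^{2(|\xi_1|-\gep\log L)_+}\le1+L^{-2}\,\bbE\, e^{2|\xi_1|/\gep}.
\]
By \eqref{eq:q} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:V}
\bbE\, e^{V}\le2\qquad\text{for large }L.
\end{equation}

\smallskip\noindent{\sl Grafting.}
Let $\xi'$ be a sequence of $n'$ IID charges. To $I=\{i_1<\dots<i_j\}$ associate the $j$ disjoint windows
\[
i_l+(l-1)b+\{1,\dots,b\},\qquad l=1,\dots,j .
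\]
They determine $I$. Let $G_I$ be the event that $\xi'$ is good on all these windows. Let $\xi^I\in\R^n$ be what remains of $\xi'$ when they are deleted. Then $\bbP(G_I)=q^j$, and $\xi^I$ is an IID sequence independent of $G_I$.

Perform the operations with indices in $I$ on each $Q\in\Gamma_I$, with all choices of blocks. The results belong to $\cP_{n'}$, and their grafts occupy exactly the $j$ windows. Given $I$, each result arises at most $(2d)^j$ times. Indeed, the only information lost is the old position of $S_i$ for $i\in I$, and this is a neighbor of the unmoved site $S_{i+1}$.

Moving $S_i$ changes the weight by a factor at least $e^{-|\xi^I_i|}$. Displaying the charges as an argument, we get from Lemma \ref{lem:block}(2) that on $G_I$
\begin{equation}\label{eq:graft}
Z_{n'}(\xi')\ \ge\ \big(c\,e^{\alpha k}\big)^j
\exp\Big(-\sum_{i\in I}|\xi_i^I|\Big)\,Z_n(\Gamma_I;\xi^I).
\end{equation}

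\smallskip\noindent{\sl Recognizing the grafts.}
Let $\nu(\xi')$ be the number of sets $I$ for which $G_I$ occurs. At most $2bj$ strings meet the windows of a given $I$, and all other strings of $\xi'$ are strings of $\xi^I$. So $g(\xi')\le2bj+g(\xi^I)$, and
\begin{equation}\label{eq:nu}
\nu(\xi')\le\binom{g(\xi')}j\le\Big(\frac{e\,g(\xi')}j\Big)^j\le(2eb)^j\,e^{g(\xi^I)/b}.
\end{equation}

We have $Z_{n'}^\theta\ge\sum_I\ind_{G_I}Z_{n'}^\theta/\nu$, where the sum is zero if $\nu=0$. Insert \eqref{eq:graft} and \eqref{eq:nu} in each term and take expectations. Using \eqref{eq:apriori} on the left, and then \eqref{eq:q} and \eqref{eq:entropy}, we obtain
\begin{align*}
L^C\ \ge\ \bbE\big[Z_{n'}^\theta\big]
&\ \ge\ \Big(\frac{c\,q\,e^{\theta\alpha k}}{\ell\,L^{\gep}}\Big)^j
\sum_I\bbE\big[e^{-V}Z_n(\Gamma_I)^\theta\big]\\
&\ \ge\ L^{-4\gep j}\binom Mj\,\bbE\big[e^{-V}Z_n(\Gamma)^\theta\big]
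\ \ge\ e^{j}\,\bbE\big[e^{-V}Z_n(\Gamma)^\theta\big].
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{eq:V}, $\bbE[Z_n(\Gamma)^{\theta/2}]\le(2L^Ce^{-j})^{1/2}$. This proves the claim.
\end{proof}

\subsection{Cutting dense polygons}
Call a vertex {\sl near} if its height is in $[-K,K]$, and let $m(Q)$ be the number of near vertices of $Q$. We now pass from $X(Q)$ to $m(Q)$. Put
\[
R=\lceil L^{4\eta}\rceil,\qquad \kappa=L^{-6d\eta}.
\]

For $i\le j$, let $\varrho(S_i,S_j)=\varrho(S_j,S_i)$ be the smaller of the numbers of near vertices in $\{S_{i+1},\dots,S_j\}$ and in the rest of $Q$. This is the distance along $Q$ when the edge leading to $S_l$ has length $1$ if $S_l$ is near and $0$ otherwise. So $\varrho$ satisfies the triangle inequality, and a $\varrho$--ball of radius $t$ contains at most $2t+1$ near vertices.

A {\sl shortcut} is a self-avoiding lattice path of at most $3\ell$ steps that joins two vertices of $Q$ at $\varrho$--distance at least $R$ and has no other vertex on $Q$. Call $Q$ {\sl irreducible} if $m(Q)\ge R$ and $Q$ has no shortcut.

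\begin{lemma}\label{lem:irr}
For large $L$, every irreducible polygon satisfies
\[
X(Q)\ge cL^{2\eta}\qquad\text{and}\qquad X(Q)\ge L^{-5d\eta}\,m(Q).
\]
\end{lemma}

\begin{proof}
The vertical projection of a near vertex on $\{x_d=0\}$ is in $\cF(Q)$. So $|\cF(Q)|\ge R/(2K+1)$. For $i=1,2$, let $N_i$ be the number of lines parallel to $e_i$ that meet $\cF(Q)$. A point is determined by its two lines, so $N_1N_2\ge|\cF(Q)|$. The last point of $\cF(Q)$ on each line is exposed. Hence $X(Q)\ge|\cF(Q)|^{1/2}$, which gives the first bound.

For the second, note that two vertices of $Q$ within distance $3\ell$ are within $\varrho$--distance $3\ell R$. To see this, cut a shortest lattice path between them at its visits to $Q$. There are at most $3\ell$ pieces, and none is a shortcut.

Let $T=12(2K+1)^d\ell R$. Suppose that $y_{0,0}\in\cF(Q)$ has no exposed point within distance $2T\ell$. Let $y_{i+1,0}$ be the next point of $\cF(Q)$ after $y_{i,0}$ in the direction $e_1$. Let $y_{i,j+1}$ be the next one after $y_{i,j}$ in the direction $e_2$. By induction these points exist for $0\le i,j\le T$, and each step has length at most $\ell$. They are all distinct.

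To each $y_{i,j}$ assign a vertex of $Q$ within distance $K$. It is a near vertex. Across one step the assigned vertices are within distance $\ell+2K\le3\ell$. So all of them lie in a $\varrho$--ball of radius $6T\ell R$. Each vertex is assigned at most $(2K+1)^d$ times. Therefore
\[
(T+1)^2\le(2K+1)^d(12T\ell R+1)=T^2+(2K+1)^d,
\]
which is false. So every near vertex is within distance $K+2T\ell$ of an exposed point. This gives $m(Q)\le(2K+4T\ell+1)^dX(Q)\le L^{5d\eta}X(Q)$.
\end{proof}

\begin{proposition}\label{prop:near}
For all large $L$ and all $n\le L$,
\[
\bbE\Big[\Big(\sum_{Q\in\cP_n}W(Q)e^{\kappa m(Q)}\Big)^{\theta/2}\Big]\le L^C .
\]
\end{proposition}

\begin{proof}
Since $\kappa R\le1$, the polygons with $m(Q)<R$ are covered by \eqref{eq:apriori}. Let $U_n$ be the expectation in the statement with the sum restricted to $m(Q)\ge R$.

By Lemma \ref{lem:irr}, an irreducible polygon with $m(Q)=m$ has $X(Q)\ge\frac12(cL^{2\eta}+mL^{-5d\eta})$. By Proposition \ref{prop:exposed}, the irreducible polygons contribute to $U_n$ at most
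\[
\sum_{m\le L}L^C\exp\Big(\tfrac12\kappa m-\tfrac12cL^{\eta}-\tfrac12mL^{-(5d+1)\eta}\Big)
\ \le\ L^{C+1}e^{-cL^\eta/2}=:\zeta .
\]

Every other polygon in the sum has a shortcut. Choose one, with endpoints $S_i$, $S_j$, $i<j$, and with $t\le3\ell$ steps. Consider the polygons with given $(i,j,t)$. Let $Q'$ consist of $S_{i+1},\dots,S_j$, followed by the $t$ vertices of the shortcut leading back to $S_i$. Let $Q''$ consist of $S_{j+1},\dots,S_n,S_1,\dots,S_i$, followed by the $t$ vertices of the shortcut leading to $S_j$.

Both are polygons with at least $R$ near vertices, and $m(Q)\le m(Q')+m(Q'')$. Their lengths $n'$, $n''$ depend only on $(n,i,j,t)$. They are smaller than $n$, since $t<R$. The root of $Q'$ has height at most $K+n'/2\le n'$ in absolute value, and similarly for $Q''$. So horizontal translations bring them into $\cP_{n'}$ and $\cP_{n''}$. Given $(i,j,t)$, the translated pair determines $Q$.

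Let the vertices of the two arcs keep their charges, and give new independent charges to the $2t$ added vertices. Then $Q'$ and $Q''$ carry independent IID charges. With probability at least $2^{-2t}$, independently of the old charges, all new charges are in $[-A,A]$. In that case $W(Q)\le(\mu e^A)^{2t}W(Q')W(Q'')$. So the polygons with given $(i,j,t)$ contribute at most $(2\mu e^A)^{2t}U_{n'}U_{n''}$. Altogether
\[
U_n\ \le\ \zeta+H\max_{n'<n}U_{n'}^2,\qquad H=3\ell L^2(2\mu e^A)^{6\ell}.
\]
Since $\ell=O(\log L)$, the factor $H$ is polynomial in $L$. So $4H\zeta\le1$ for large $L$. As $U_n=0$ for $n<R$, induction gives $U_n\le2\zeta$ for all $n\le L$.
\end{proof}

\subsection{Long visits to the unfavorable solvent}

\begin{proof}[Proof of Theorem \ref{th:key}]
Take $n=L$ and $\delta=L^{-7d\eta}$. The weight of $Q$ at $h_c(\gl)-\delta$ is $W(Q)e^{2\gl\delta\cN(Q)}$, where $W$ is still the critical weight. If $\cN(Q)\le m(Q)(\log L)^2$, this is at most $W(Q)e^{\kappa m(Q)}$ for large $L$, and Proposition \ref{prop:near} applies.

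Sort the remaining polygons by $m=m(Q)$ and by the sequence $(\Delta(S_i))_{i\le L}$. This sequence can change value only at a near vertex. So for each $m$ there are at most $3(4L)^m$ classes. All polygons of a class have the same weight, and there are at most $|\cP_L|\le L^C\mu^L$ of them, by \eqref{eq:HW}.

By \eqref{eq:allbelow} and the strict Jensen inequality, $\bbE\, e^{\theta\xi_1/2}=e^{-2c_0}$ for some $c_0>0$. Hence $\bbE\, e^{\theta\xi_1\Delta(x)/2}\le e^{-2c_0\Delta(x)}$ for all $x$. For large $L$, a class therefore contributes to the moment of order $\theta/2$ at most
\[
L^C e^{(\gl\theta\delta-2c_0)\cN}\le L^Ce^{-c_0m(\log L)^2}.
\]
The sum over all classes is at most $L^C$.

We have shown that $\bbE[Z_L^{\theta/2}]\le L^C$ at $h_c(\gl)-L^{-7d\eta}$. By Jensen's inequality the same holds with the exponent $\gamma\le\theta/2$. Since $\eta$ is arbitrarily small and $Z_L$ is non-increasing in $h$, the theorem follows.
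\end{proof}

\section{The order of the transition and the path estimates}\label{sec:order}

It remains to pass from polygons to open chains. Let $\overline Z_n$ be the total weight of the self-avoiding walks $(S_1,\dots,S_n)$ with $S_1\in\{je_d:|j|\le n+1\}$. The total weight of the walks with $n$ vertices starting at any given site is at most $\overline Z_n$. Indeed, a starting height beyond $\pm(n+1)$ gives the same weights as the height $\pm(n+1)$.

\begin{lemma}\label{lem:open}
For all $h$, all $s\in(0,1]$ and all $n\ge2$,
\[
\bbE\big[\overline Z_n^{\,s}\big]\le e^{C\sqrt n}\,\bbE\big[Z_{4n}^s\big]^{1/4}.
\]
\end{lemma}

\begin{proof}
Unfold each walk in the first coordinate and then in the second. After a reflection and a translation in these coordinates, the walk lies in $\{x_1\ge1,\ x_2\ge1\}$, starts on $\{x_2=1\}$ and ends on $\{x_1=1\}$. This map preserves weights and is at most $e^{C\sqrt n}$--to--one. Sort the images by their two endpoints into at most $n^C$ classes.

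Let $\sigma_i$ be the reflection $x_i\mapsto1-x_i$, and let $\pi_1,\dots,\pi_4$ belong to one class. Run through $\pi_1$ forwards, $\sigma_1\pi_2$ backwards, $\sigma_1\sigma_2\pi_3$ forwards and $\sigma_2\pi_4$ backwards. The four walks lie in disjoint quadrants and form a polygon. A fixed horizontal translation brings it into $\cP_{4n}$. So $Z_{4n}$ dominates the product of four independent copies of the total weight of the class. Take moments and sum over the classes.
\end{proof}

Fix $\eta>0$. Since $n^{-\eta}\le(4n)^{-\eta/2}$ for $n\ge4$, Theorem \ref{th:key} and Lemma \ref{lem:open} give, for large $n$,
\begin{equation}\label{eq:open}
\bbE\big[\overline Z_n^{\,\gamma}\big]\le e^{C\sqrt n}\qquad\text{at }h=h_c(\gl)-n^{-\eta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Cut a long walk into pieces of $n$ vertices and drop the avoidance between different pieces. Each piece contributes at most $2d$ times an independent copy of $\overline Z_n$. The last, incomplete piece does not affect the growth rate. By the law of large numbers and Jensen's inequality,
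\[
\tf(\gl,h)\le\frac1n\,\bbE\log\big(2d\,\overline Z_n\big)
\le\frac{\log 2d}n+\frac1{\gamma n}\log\bbE\big[\overline Z_n^{\,\gamma}\big].
\]
So \eqref{eq:open} gives $\tf(\gl,h_c(\gl)-n^{-\eta})\le Cn^{-1/2}$. For small $\delta$, take $n=\lfloor\delta^{-1/\eta}\rfloor$. Then $n^{-\eta}\ge\delta$, and hence
\[
\tf(\gl,h_c(\gl)-\delta)\le C\delta^{1/(2\eta)}.
\]
As $\eta>0$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:path}]
Let $h'=h_c(\gl)-N^{-\eta}$, and display the dependence on $h$. A probability is at most its $\gamma$--th power, so
\[
\bP^a_{N,\go}(\cN\ge m)\le
\bigg(e^{-2\gl(h-h')m}\,\frac{Z^a_{N,\go}(h')}{Z^a_{N,\go}(h)}\bigg)^{\gamma}.
\]
A polygon with a lowest vertex at the origin has $\cN=0$. Hence $Z^\rc_{N,\go}(h)\ge p_N\mu^{-N}$. Truncating such polygons of length $N+1$ or $N+2$, and using \eqref{eq:HW}, gives $Z^\rf_{N,\go}(h)\ge e^{-C\sqrt N}$. For the numerators, use $Z^\rc_{N,\go}\le Z_N$ with Theorem \ref{th:key}, and $Z^\rf_{N,\go}\le2d\,\overline Z_N$ with \eqref{eq:open}.
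\end{proof}

\section{Further results and considerations}\label{sec:further}

\subsection{The order parameter}
The density of monomers in the unfavorable solvent also vanishes to infinite order. By Jensen's inequality,
\[
Z^\rf_{N,\go}(h-\delta)\ge Z^\rf_{N,\go}(h)\exp\big(2\gl\delta\,\bE^\rf_{N,\go}[\cN]\big).
\]
Since $Z^\rf_{N,\go}(h)\ge e^{-C\sqrt N}$, at $h=h_c(\gl)-\delta$ we have almost surely
\[
\limsup_{N\to\infty}\frac1N\,\bE^\rf_{N,\go}[\cN]\le\frac{\tf(\gl,h_c(\gl)-2\delta)}{2\gl\delta}.
\]
The right-hand side is $o(\delta^k)$ for every $k$, by Theorem \ref{th:main}.

\subsection{Random adsorption}
Take $\Delta(x)=\ind_{\{x_d=-1\}}$ in \eqref{eq:weight}. This describes a self-avoiding heteropolymer interacting with a penetrable plane. Restricting all walks and polygons to $\{x_d\ge-1\}$ makes the plane impenetrable. In both cases $h_c(\gl):=\inf\{h\in\R:\tf(\gl,h)=0\}$ is finite.

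\begin{proposition}\label{prop:ads}
Consider either adsorption model in dimension $d\ge3$. Suppose that the quenched and annealed critical points differ, that is,
\[
\limsup_{N\to\infty}\frac1N\log\bbE Z^\rf_{N,\go}>0\qquad\text{at }h=h_c(\gl).
\]
Then Theorems \ref{th:main}, \ref{th:path} and \ref{th:key} hold.
\end{proposition}

\begin{proof}
Apart from two points, the proofs use only that $\Delta$ is a $[0,1]$--valued function of the height, zero on $\{x_d\ge0\}$ and constant on $\{x_d\le-2\}$.

The first point is the bound $\theta\le1$ in \eqref{eq:theta}. If $1\in\Theta$, then \eqref{eq:apriori} and Lemma \ref{lem:open} with $s=1$ give $\bbE Z^\rf_{N,\go}\le e^{C\sqrt N}$. This contradicts the assumption, so $\theta<1$. The second point is the treatment of the polygons with $\cN(Q)>m(Q)(\log L)^2$. There are none now, because $\cN(Q)\le m(Q)$.

In the impenetrable case, replace $B$ by $B\cap\{x_d\ge-1\}$, which is still $2$--connected, and require shortcuts to stay in $\{x_d\ge-1\}$. In Lemma \ref{lem:surgery}, the paths from $v$ and $v'$ to $B$ have heights between $0$ and $u_d$, so they are allowed. The shortest paths in Lemma \ref{lem:irr} are allowed because their endpoints are. The links lie at positive heights, and all the other constructions preserve heights.
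\end{proof}

\subsection{What remains open}
The proof gives no explicit rate in Theorem \ref{th:main}, because we do not control how the length $n_0$ grows as $s\searrow\theta$. In particular we do not know whether the behavior $\exp(-c/\sqrt\delta)$, predicted for directed pinning in \cite{TC,DR}, persists with excluded volume.

The case $d=2$ is not covered. Lemmas \ref{lem:irr} and \ref{lem:open} both use two horizontal directions. When the interface is a line, a long adsorbed segment may have only a bounded number of exposed points.

Finally, the factors $D_N^a$ in Theorem \ref{th:path} come from the counting and unfolding estimates for the self-avoiding walk without disorder. We expect $\cN$ to be tight in probability for $h>h_c(\gl)$, as Alexander and Zygouras proved for directed pinning \cite{AZ}. Our estimates do not give this.

\begin{thebibliography}{99}

\bibitem{AZ} K. S. Alexander and N. Zygouras, \textit{Path properties of the disordered pinning model in the delocalized regime}, Ann. Appl. Probab. {\bf 24} (2014), 599--615.

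\bibitem{BGL} Q. Berger, G. Giacomin and H. Lacoin, \textit{Disorder and critical phenomena: the $\alpha=0$ copolymer model}, Probab. Theory Related Fields {\bf 174} (2019), 787--819.

\bibitem{BG} T. Bodineau and G. Giacomin, \textit{On the localization transition of random copolymers near selective interfaces}, J. Statist. Phys. {\bf 117} (2004), 801--818.

\bibitem{BGLT} T. Bodineau, G. Giacomin, H. Lacoin and F. L. Toninelli, \textit{Copolymers at selective interfaces: new bounds on the phase diagram}, J. Statist. Phys. {\bf 132} (2008), 603--626.

\bibitem{BdH} E. Bolthausen and F. den Hollander, \textit{Localization transition for a polymer near an interface}, Ann. Probab. {\bf 25} (1997), 1334--1366.

\bibitem{CW} M. S. Causo and S. G. Whittington, \textit{A Monte Carlo investigation of the localization transition in random copolymers at an interface}, J. Phys. A {\bf 36} (2003), L189--L195.

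\bibitem{CDDHLS} X. Chen, V. Dagard, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, \textit{The Derrida--Retaux conjecture on recursive models}, Ann. Probab. {\bf 49} (2021), 637--670.

\bibitem{DR} B. Derrida and M. Retaux, \textit{The depinning transition in presence of disorder: a toy model}, J. Statist. Phys. {\bf 156} (2014), 268--290.

\bibitem{DGHM} H. Duminil-Copin, S. Ganguly, A. Hammond and I. Manolescu, \textit{Bounding the number of self-avoiding walks: Hammersley--Welsh with polygon insertion}, Ann. Probab. {\bf 48} (2020), 1644--1692.

\bibitem{GHLO} T. Garel, D. A. Huse, S. Leibler and H. Orland, \textit{Localization transition of random chains at interfaces}, Europhys. Lett. {\bf 8} (1989), 9--13.

\bibitem{GT} G. Giacomin and F. L. Toninelli, \textit{Estimates on path delocalization for copolymers at selective interfaces}, Probab. Theory Related Fields {\bf 133} (2005), 464--482.

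\bibitem{GTsmooth} G. Giacomin and F. L. Toninelli, \textit{Smoothing effect of quenched disorder on polymer depinning transitions}, Commun. Math. Phys. {\bf 266} (2006), 1--16.

\bibitem{HIMSW} N. Habibzadah, G. K. Iliev, R. Martin, A. Saguia and S. G. Whittington, \textit{The order of the localization transition for a random copolymer}, J. Phys. A {\bf 39} (2006), 5659--5667.

\bibitem{HTW} J. M. Hammersley, G. M. Torrie and S. G. Whittington, \textit{Self-avoiding walks interacting with a surface}, J. Phys. A {\bf 15} (1982), 539--571.

\bibitem{HW} J. M. Hammersley and D. J. A. Welsh, \textit{Further results on the rate of convergence to the connective constant of the hypercubical lattice}, Quart. J. Math. Oxford (2) {\bf 13} (1962), 108--110.

\bibitem{Kesten} H. Kesten, \textit{On the number of self-avoiding walks}, J. Math. Phys. {\bf 4} (1963), 960--969.

\bibitem{Lacoin} H. Lacoin, \textit{The localization transition for the directed polymer in a random environment is smooth}, arXiv:2505.13382.

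\bibitem{Madras} N. Madras, \textit{A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons}, J. Statist. Phys. {\bf 78} (1995), 681--699.

\bibitem{MS} N. Madras and G. Slade, \textit{The self-avoiding walk}, Birkh\"auser, Boston, 1993.

\bibitem{MW} N. Madras and S. G. Whittington, \textit{Localization of a random copolymer at an interface}, J. Phys. A {\bf 36} (2003), 923--938.

\bibitem{MRT} A. Maritan, M. P. Riva and A. Trovato, \textit{Heteropolymers in a solvent at an interface}, J. Phys. A {\bf 32} (1999), L275--L280.

\bibitem{MCW} R. Martin, M. S. Causo and S. G. Whittington, \textit{Localization transition for a randomly coloured self-avoiding walk at an interface}, J. Phys. A {\bf 33} (2000), 7903--7918.

\bibitem{Monthus} C. Monthus, \textit{On the localization of random heteropolymers at the interface between two selective solvents}, Eur. Phys. J. B {\bf 13} (2000), 111--130.

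\bibitem{TC} L.-H. Tang and H. Chat\'e, \textit{Rare-event induced binding transition of heteropolymers}, Phys. Rev. Lett. {\bf 86} (2001), 830--833.

\bibitem{T} F. L. Toninelli, \textit{Disordered pinning models and copolymers: beyond annealed bounds}, Ann. Appl. Probab. {\bf 18} (2008), 1569--1587.

\end{thebibliography}
\end{document}
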